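\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Wc}{\mathcal W}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Sim}{\mathsf{Sim}}
\newcommand{\vs}{\textsc{VectorSum}}
\newcommand{\wfpt}{\mathsf{W[1]}\ne\mathsf{FPT}}
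\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.}}

\title{Parameterized Inapproximability Hypothesis under the Hardness of\\ Juntas, Sparse Parities, or Planted $k$-SUM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Parameterized Inapproximability Hypothesis (PIH) is the parameterized counterpart of the PCP theorem. It says that no $f(K)\cdot N^{O(1)}$-time algorithm can tell a satisfiable 2CSP with $K$ variables and alphabet size $N$ from one in which every assignment violates a constant fraction of the constraints. Guruswami, Lin, Ren, Sun, and Wu derived PIH from the Exponential Time Hypothesis (ETH), which recent preprints refute. Deriving it from $\wfpt$ is open.

We derive PIH from an average-case form of $\wfpt$ that contains no gap and asserts no exponential time bound. If PIH fails, then the $\mathsf{W[1]}$-hard problem $k$-\vs{} is fixed-parameter tractable whenever the vectors outside the solution are random and have dimension at least $D(k)\log n$, even with noise. In particular, PIH holds unless $k$-juntas and noisy $k$-sparse parities can be learned from uniform examples in time $f(k)\cdot n^{O(1)}$. It also follows from the hardness of planted $k$-SUM with large moduli.

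The proof amplifies the gap while keeping the alphabet polynomial. We plant many solutions at every node of a tree, so that one short address serves all levels at once, and we remove the solutions one at a time by a hybrid argument.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A problem with input size $n$ and parameter $k$ is \emph{fixed-parameter tractable} (FPT) if it can be solved in time $f(k)\cdot n^{O(1)}$ for some computable $f$. The assumption $\wfpt$ plays the role of $\mathsf P\ne\mathsf{NP}$ in this theory, but there is no PCP theorem to go with it. The missing statement is the Parameterized Inapproximability Hypothesis (PIH)~\cite{LRSZ20}: no FPT algorithm approximates 2CSP, parameterized by the number of variables, within some constant factor.

Approximating \textsc{$k$-SetCover} and \textsc{$k$-Clique} has been proved $\mathsf{W[1]}$-hard by arguments that avoid PIH~\cite{KLM19,Lin21,GR26,LZ26}. For \textsc{Max $k$-Coverage} and \textsc{$k$-Median}, PIH cannot be avoided, because their constant-factor inapproximability implies it~\cite{KLM24}.

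Earlier derivations of PIH are of two kinds. The first kind starts from an assumption that already has a gap, such as Gap-ETH or the Strongish Planted Clique Hypothesis~\cite{MRS21}. The second kind starts from ETH. Guruswami, Lin, Ren, Sun, and Wu~\cite{GLRSW24a} proved PIH under ETH and then obtained an almost optimal time lower bound~\cite{GLRSW24b}, which Bafna, Karthik, and Minzer sharpened~\cite{BKM25}. These proofs use more than hardness. A sparse formula can be cut into vectors on which every constraint is linear or acts coordinate by coordinate, and such constraints can all be checked at once. A general $\mathsf{W[1]}$ instance consists of arbitrary tables, which have no such structure.

The question has become more pressing. In October 2026, preprints by OpenAI and Anthropic gave subexponential algorithms for 3SAT, refuting ETH and with it Gap-ETH; see~\cite{MHG26} for an account. We do not use those algorithms.

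In this paper we derive PIH from problems whose tables have no structure at all. The best known of them is learning juntas. A \emph{$k$-junta} is a function $F\colon\{0,1\}^n\to\{0,1\}$ that depends on at most $k$ unknown coordinates. The learner sees examples $(a,F(a))$ with $a$ uniform, and must identify $F$ with probability at least $2/3$.

\begin{theorem}\label{thm:junta-intro}
If no randomized algorithm learns $k$-juntas in time $f(k)\cdot n^{O(1)}$ for a computable $f$, then PIH holds.
\end{theorem}

Learning juntas is a long-standing open problem~\cite{Blu03,MOS04}. Every algorithm we know of takes time $n^{\Omega(k)}$~\cite{MOS04,Val15}. Theorem~\ref{thm:junta-intro} needs only that the exponent of $n$ is unbounded, however slowly it grows.

The theorem is a special case of a result about $k$-\vs{}. Here we are given $k$ lists of $n$ vectors in $\F_2^m$ and a target $y$, and we must pick one vector from each list so that they sum to $y$. This problem is $\mathsf{W[1]}$-hard already when $m/\log n$ is bounded by a function of $k$~\cite{ALW14,BGGS16}, and it is the starting point of Lin's hardness proof for approximating \textsc{$k$-Clique}~\cite{Lin21}.

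\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:main-intro}
If PIH fails, then for some computable $D$, $k$-\vs{} in dimension $m\ge D(k,\gamma)\log n$ can be solved in time $f(k,\gamma)\cdot(nm)^{O(1)}$, provided that the vectors outside the solution are uniformly random. The solution vectors may be arbitrary, and a $\frac12-\gamma$ fraction of the bits of the target may be wrong.
\end{theorem}

The hardness assumption in Theorem~\ref{thm:main-intro} has no gap in the sense that matters for CSPs: in an unsatisfiable instance, every $k$-tuple becomes a solution once a single one of its vectors is rewritten. To our knowledge, this is the first derivation of PIH from an assumption that neither contains a gap nor asserts an exponential time bound.

We do \emph{not} derive PIH from the worst-case assumption $\wfpt$. Our assumption implies $\wfpt$, and we do not know the converse. What separates Theorem~\ref{thm:main-intro} from that goal is the proviso that the vectors outside the solution are random.

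\paragraph{Application Highlight: Learning with Noise}
The conclusion for juntas tolerates noise and uses few examples.

\begin{theorem}\label{thm:learning}
Suppose PIH fails. Then there are computable $f,D'$ and a randomized algorithm that learns $k$-juntas with probability at least $0.9$, in time $f(k,\gamma)\cdot n^{O(1)}$ and from at most $D'(k,\gamma)\log n$ uniform examples, even if each label is flipped independently with probability $\eta\le\frac12-\gamma$.
\end{theorem}

This contains Theorem~\ref{thm:junta-intro}. Parities of $k$ variables are $k$-juntas, so PIH also follows if learning $k$-sparse parities with noise is not FPT. It even follows if noiseless $k$-sparse parities cannot be learned in FPT time from $D'(k)\log n$ examples for any computable $D'$.

\paragraph{Application Highlight: Planted $k$-SUM}
In planted $k$-SUM modulo $Q$, we are given $k$ lists of $n$ independent uniform residues, together with the sum of one residue from each list. The positions of the summands are fixed in advance, and we must find them.

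\begin{theorem}\label{thm:ksum}
Suppose PIH fails. Then there are computable $f,D'$ such that planted $k$-SUM modulo any $Q\ge n^{D'(k)}$ can be solved with probability at least $0.8$ in time $f(k)\cdot(n\log Q)^{O(1)}$.
\end{theorem}

Large moduli form the sparse regime studied in~\cite{ASSVV24}. The theorem does not cover the modulus $Q\approx n^k$ of the usual average-case $k$-SUM conjecture.

\paragraph{Application Highlight: Coverage and Clustering}
The known reductions from PIH~\cite{CGKLL19,LRSZ20} (see also~\cite{KLM24}) now apply under each of these assumptions.

\begin{corollary}
Assume that learning juntas is not FPT. Then for every $\eps>0$, no FPT algorithm approximates \textsc{Max $k$-Coverage} within $1-\frac1e+\eps$, \textsc{$k$-Median} within $1+\frac2e-\eps$, or \textsc{$k$-Means} within $1+\frac8e-\eps$. For some $\eps>0$, no FPT algorithm approximates \textsc{Directed Odd Cycle Transversal} within $1+\eps$.
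\end{corollary}

\paragraph{Paper Organization}
Section~\ref{sec:overview} explains the ideas and lists open problems. Section~\ref{sec:prelim} fixes notation and quotes standard tools. Section~\ref{sec:main} proves the theorems from three lemmas. These are the hybrid argument (Section~\ref{sec:hybrid}), a PCP (Section~\ref{sec:pcp}), and a reduction from search to distinguishing (Section~\ref{sec:search}).

\section{Technical Overview}\label{sec:overview}

View each list as a table, and a position in it as an \emph{address} of $\log n$ bits. A prover names an address in each table and states the vector stored there. The parallel PCPs of~\cite{GLRSW24a} can verify that the stated vectors have the right sum. The difficulty is to verify that they really occur in the tables.

A constraint over an alphabet of size $n^{O(1)}$ sees $O(1)$ addresses. A prover who lies about one table out of $k$ is therefore caught with probability $O(1/k)$. Checking $t$ tables at once multiplies this probability by $t$, but it raises the alphabet size to $n^t$. We need many instances to share the \emph{same} addresses.

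\subsection{Sharing Addresses along a Tree}

Treat the target as one more table, so that an instance relates $b=k+1$ tables. Take $b$ groups of $b$ tables, each with $N$ addresses. Inside each group, plant $N/2$ disjoint solutions, which we call \emph{threads}.

The choice of a thread in a group behaves like a new variable with $N/2$ values. Its value is determined by the address used in \emph{any one} table of the group. We can therefore plant a second-level instance whose $b$ variables are the threads of the $b$ groups. Its vectors are appended to the existing table entries, so the addresses get no longer. For every way of picking one table from each group, we add a separate relation on fresh coordinates.

Now suppose that nothing is planted and all entries are random. Then no relation can be satisfied honestly. A cheating prover must lie about one table in every group. To escape the second level, he must also lie about \emph{all} tables of some group. So he is honest on at most a $(1-1/b)^2$ fraction of the tables. With $b$ levels this fraction is below $1/e$, and the number of addresses has grown only by the factor $2^b$.

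\subsection{The Hybrid Argument}

An algorithm for gap CSP thus distinguishes the fully planted tree from a random one. We remove the threads one at a time, from the root downwards. There are $O_k(n)$ threads, so the algorithm notices a random removal with advantage $\Omega_k(1/n)$.

We embed the given \vs{} instance in that single thread. The threads at higher nodes are already gone, so nothing else depends on the unknown solution. The threads at lower nodes are generated by the reduction itself, and every candidate solution continues downwards along them. No single step changes the value of the CSP by much. The gap appears only between the two ends of the sequence.

The randomness of the non-solution vectors is used twice. It lets the same tables host a new instance for each thread. It also makes different relations independent, so that a node whose threads are gone reveals nothing about the threads below it.

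\paragraph{Relation to Earlier Techniques}
The part that we believe is new is the use of planted threads to share addresses across levels. The other ingredients have known sources. Hybrid arguments along trees go back to~\cite{GGM86}, and inapproximability from average-case assumptions to~\cite{Fei02}. Fact~\ref{fact:tree} is a standard observation from perfect hashing (cf.~\cite{FK84}). Our PCP runs a long-code test~\cite{BGS98} on all coordinates in parallel, following~\cite{GLRSW24a,GLRSW24b}. The use of the Goldreich--Levin theorem follows~\cite{IN96}. Success amplification by random embedding appears in~\cite{HS23}; see also~\cite{ASSVV24}. Juntas were reduced to noisy parities in~\cite{FGKP09}, and the proof of Theorem~\ref{thm:ksum} uses classical Riesz products.

\subsection{Future Works}

The main question is still whether $\wfpt$ implies PIH. By Theorem~\ref{thm:main-intro}, a worst-case to average-case reduction for $k$-\vs{} in large dimension would suffice for the randomized form of this implication.

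Our reduction increases the parameter enormously, so it does not recover the almost optimal exponents of~\cite{GLRSW24b,BKM25}. We also do not know whether the hardness of juntas rules out $o(k)$-approximations for \textsc{$k$-Clique}, or whether Theorem~\ref{thm:ksum} extends to $Q\approx n^k$.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and $|v|$ for Hamming weight. Logarithms have base $2$. Throughout, $k\ge1$, $n\ge2$, and $1/\gamma\ge2$ are integers. \emph{FPT time} means a computable function of the parameters times a fixed polynomial in the input size. Algorithms are clocked, so their time bounds hold on all inputs. We allow uniform sampling from explicit finite sets; simulating it with fair coins causes an exponentially small error, which we ignore.

\subsection{Constraint Satisfaction Problems}

A 2CSP $G$ has $K$ variables over a finite alphabet and a multiset of constraints, each on two variables. Its value $\val(G)$ is the largest fraction of constraints satisfied by one assignment. In \emph{$\eps$-Gap CSP} we must distinguish $\val(G)=1$ from $\val(G)<1-\eps$, and the parameter is $K$.

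\begin{hypothesis}[PIH]
For some $\eps>0$, no bounded-error randomized algorithm decides $\eps$-Gap CSP in FPT time.
\end{hypothesis}

This is the formulation of~\cite{GLRSW24b}, strengthened to randomized algorithms.

\subsection{Planted \textsc{VectorSum}}

An instance consists of lists $A_1,\dots,A_k\colon[n]\to\F_2^m$ and a target $y\in\F_2^m$.

\begin{definition}[Planted Instance]\label{def:planted}
Fix any $x^*\in[n]^k$ and any $v_1,\dots,v_k,y\in\F_2^m$ with $|y+\sum_iv_i|\le(\frac12-\gamma)m$. Set $A_i(x_i^*)=v_i$, and draw all other vectors $A_i(x)$ independently and uniformly. We call $(A,y)$ a \emph{planted instance} with parameters $(k,\gamma,n,m)$ and solution $x^*$.
\end{definition}

We also use two fully random distributions. Under $\Uc$, both $A$ and $y$ are uniform. Under $\Pc_w$, we independently draw a uniform $A$, a uniform $x^*\in[n]^k$, and a uniform $e\in\F_2^m$ of weight exactly $w$. We then output $(A,y)$ with $y=e+\sum_iA_i(x_i^*)$.

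\subsection{Standard Tools}

\begin{fact}[Hoeffding~\cite{Hoe63}]\label{fact:hoeffding}
Consider $d$ independent bits of mean $\mu$, or $d$ bits sampled without replacement from a population of mean $\mu$. Their average is at least $\mu+\theta$ with probability at most $e^{-2\theta^2d}$. The same bound holds for being at most $\mu-\theta$.
\end{fact}

\begin{fact}[Linearity Test~\cite{BLR93}]\label{fact:blr}
Let $Z$ be a map between finite abelian groups with $\Pr_{g,h}[Z_g+Z_h\ne Z_{g+h}]\le\delta<1/6$. Then some homomorphism differs from $Z$ on at most a $2\delta$ fraction of the inputs.
\end{fact}

\begin{fact}[Goldreich--Levin~\cite{GL89}; see \cite{OD14}]\label{fact:gl}
Given $\theta>0$ and query access to $F\colon\F_2^{M}\to\{\pm1\}$, a randomized algorithm outputs a list in time $\mathrm{poly}(M,1/\theta)$. With probability at least $1/2$, the list contains every $s$ for which $\hat F(s)=\E_\rho[F(\rho)(-1)^{\langle\rho,s\rangle}]$ has absolute value at least $\theta$.
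\end{fact}

For a random variable $X$ on a finite set, let $\Delta(X)$ be its relative entropy, in bits, with respect to the uniform distribution. This is the logarithm of the size of the set minus the entropy of $X$. It is convex in the law of $X$. By Pinsker's inequality, $X$ is within statistical distance $\sqrt{\Delta(X)}$ of uniform.

\begin{fact}[Shearer's Lemma~\cite{CGFS86}]\label{fact:shearer}
Let $X=(X_1,\dots,X_M)$ take values in $\Sigma^M$. Let $S\subseteq[M]$ be a random set, independent of $X$, that contains each index with probability exactly $\lambda$. Then $\E_S[\Delta(X_S)]\le\lambda\Delta(X)$.
\end{fact}

\section{Proof of the Main Theorems}\label{sec:main}

\begin{theorem}[Formal Version of Theorem~\ref{thm:main-intro}]\label{thm:main}
Suppose that a bounded-error randomized algorithm decides $\frac1{750}$-Gap CSP in FPT time. Then there are computable functions $f,D$, a constant $c$, and a randomized algorithm with the following property. For all $k,\gamma,n$ and $m\ge D(k,\gamma)\log n$, given a planted instance with parameters $(k,\gamma,n,m)$, it outputs the solution with probability at least $0.9$ in time $f(k,\gamma)\cdot(nm)^c$.
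\end{theorem}

The probability is over the non-solution vectors and the coins of the algorithm. The bound holds for every choice of $x^*,v_1,\dots,v_k,y$ allowed in Definition~\ref{def:planted}.

\subsection{Reduction from \textsc{VectorSum} to Tree Instances}

Let $b=k+1$. Consider the complete $b$-ary tree of depth $b$. Its nodes are the strings $\nu$ over $\{0,\dots,k\}$ of length $|\nu|\le b$, and the children of $\nu$ are $\nu0,\dots,\nu k$. Let $\Lc$ be the set of its $b^b$ leaves.

A \emph{transversal} at an internal node $\nu$ is a tuple of leaves $\tau=(\tau_0,\dots,\tau_k)$ in which $\nu i$ is a prefix of $\tau_i$ for every $i$. Let $\Tc_\nu$ be the set of transversals at $\nu$, and let $\Tc$ be the union of these disjoint sets.

\begin{fact}\label{fact:tree}
Every set $S$ of at least half of the leaves contains a transversal.
\end{fact}
\begin{proof}
Consider the subtree formed by the prefixes of the leaves in $S$. If $S$ contains no transversal, then every node has at most $k$ children in this subtree. Hence $|S|\le k^b=(1-1/b)^b|\Lc|<|\Lc|/2$.
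\end{proof}

Given $k,\gamma,n$, we set
\begin{equation}\label{eq:params}
N=2^bn,\qquad \ell=\lceil\log N\rceil,\qquad d=4\gamma^{-2}\left\lceil\log\left(200\cdot2^{b+1}|\Tc|\right)\right\rceil,\qquad m(k,\gamma,n)=|\Tc|\,\ell\,d.
\end{equation}
Both $|\Tc|$ and $d$ depend only on $k$ and $\gamma$. The quantity $p=e^{-\gamma^2d/2}$ satisfies
\begin{equation}\label{eq:p}
2^{b+1}\sqrt p\le\frac1{200|\Tc|}.
\end{equation}
Call a vector in $\F_2^d$ \emph{light} if its weight is at most $(\frac12-\frac\gamma2)d$. We refer to the rows of a matrix in $\F_2^{\ell\times d}$ as its \emph{lanes}.

\begin{definition}[Tree Instance]\label{def:tree}
A \emph{tree instance} consists of a table $u_{\tau,i}\colon[N]\to\F_2^{\ell\times d}$ for every $\tau\in\Tc$ and $i\in\{0,\dots,k\}$. Given one address per leaf, $z\in[N]^{\Lc}$, let
\[
s_\tau(z)=\sum_{i=0}^ku_{\tau,i}(z_{\tau_i}).
\]
\begin{itemize}
\item It is a \emph{yes-instance} if there are $z$ and $\Lambda\subseteq[\ell]$ with $|\Lambda|\ge\ell/2$ such that lane $j$ of $s_\tau(z)$ is light for all $\tau\in\Tc$ and all $j\in\Lambda$.
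\item It is a \emph{no-instance} if for every $z$ and \emph{every} $\tau\in\Tc$, fewer than $\ell/2$ lanes of $s_\tau(z)$ are light.
\end{itemize}
\end{definition}

The next lemma is the core of the paper. It is proved in Section~\ref{sec:hybrid}.

\begin{lemma}[Hybrids]\label{lem:hybrid}
Let $m=m(k,\gamma,n)$ and $0\le w\le(\frac12-\gamma)m$. There are an efficiently computable integer $R\le b^bN$ and distributions $H_0,\dots,H_R$ on tree instances with the following properties.
\begin{enumerate}[label=\textbf{(R\arabic*)}]
\item A sample from $H_0$ is a no-instance with probability at least $0.99$.
\item A sample from $H_R$ is a yes-instance with probability at least $0.99$.
\item There is a randomized algorithm $\Sim$, running in FPT time given $k,\gamma,w$, such that for all $r\in[R]$ the output $\Sim(r,A,y)$ has law $H_{r-1}$ if $(A,y)\sim\Uc$, and law $H_r$ if $(A,y)\sim\Pc_w$.
\end{enumerate}
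\end{lemma}

\subsection{Reduction from Tree Instances to Gap CSP}

In a no-instance every transversal fails, and by Fact~\ref{fact:tree} a prover must lie about half of the leaves to avoid them all. Section~\ref{sec:pcp} turns this into a gap.

\begin{lemma}[PCP]\label{lem:pcp}
A deterministic algorithm maps a tree instance, in FPT time, to a 2CSP $G$ whose alphabet has size at most $(2N)^5$. The number of variables of $G$ is a computable function of $k$ and $\gamma$. Yes-instances give $\val(G)=1$, and no-instances give $\val(G)<1-\frac1{750}$.
\end{lemma}

\subsection{Putting Everything Together}

The two lemmas above yield a distinguisher with small advantage. The last lemma, proved in Section~\ref{sec:search}, turns it into a solver without using many more coordinates.

\begin{lemma}[Search]\label{lem:search}
Suppose that a randomized algorithm $\Dc$, given $k,\gamma,w$, runs in FPT time. Suppose that for all $k,\gamma,n$, for $m=m(k,\gamma,n)$, and for all $w\le(\frac12-\gamma)m$,
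\[
\Pr_{\Pc_w}[\Dc\text{ accepts}]-\Pr_{\Uc}[\Dc\text{ accepts}]\ge\alpha:=\frac1{2b^bN}.
\]
Then the conclusion of Theorem~\ref{thm:main} holds.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reduce the error of the gap CSP algorithm to $0.01$ and compose it with Lemma~\ref{lem:pcp}. Let $q_r$ be the probability that the result accepts a sample from $H_r$. By \textbf{(R1)} and \textbf{(R2)}, $q_0\le0.02$ and $q_R\ge0.98$.

Let $\Dc$ pick $r\in[R]$ uniformly and run this algorithm on $\Sim(r,A,y)$. By \textbf{(R3)}, its advantage is
\[
\frac1R\sum_{r=1}^R(q_r-q_{r-1})=\frac{q_R-q_0}R\ge\frac{0.96}{b^bN}\ge\alpha.
\]
It runs in FPT time, so Lemma~\ref{lem:search} applies.
\end{proof}

If PIH fails, then the hypothesis of Theorem~\ref{thm:main} holds. We call the resulting algorithm the \emph{solver}.

\begin{proof}[Proof of Theorems~\ref{thm:learning} and~\ref{thm:junta-intro}]
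Let $F$ be the junta. For nonempty $T\subseteq[n]$, let $\frac12+\mu_T$ be the probability that the label of an example $a$ equals $\bigoplus_{i\in T}a_i$. Then $\mu_T$ is $\frac12-\eta$ times the Fourier coefficient of $(-1)^F$ at $T$, and that coefficient is an integer multiple of $2^{-k}$. So either $\mu_T=0$ or $|\mu_T|\ge\theta:=\gamma2^{-k}$. There are at most $2^k$ sets with $\mu_T\ne0$, and their union is the set of relevant variables.

Let $m\ge5\theta^{-2}$ be the least integer that is at least $D(j,\theta/2)\log n$ for all $j\le k$. One \emph{round} works as follows.
\begin{itemize}
\item Pick a uniform $j\in[k]$, a uniform bit $\beta$, and a uniform coloring $[n]\to\{0,\dots,j\}$.
\item Draw $m$ fresh examples. Each variable gives a column in $\F_2^m$. For $i\in[j]$, let list $i$ hold the columns of color $i$, padded to length $n$ with uniform vectors. Let $y$ be the vector of labels, with $\beta$ added to each.
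\item Run the solver with parameters $(j,\theta/2,n,m)$. If it returns $j$ columns of variables, record that set of variables.
\end{itemize}
Fix $T$ with $\mu_T\ne0$. With probability at least $\frac1{2k}(k+1)^{-k}$, all of the following hold: $j=|T|$; the bit $\beta$ is $1$ exactly if $\mu_T<0$; the elements of $T$ get the colors $1,\dots,j$; and all other relevant variables get color $0$.

Suppose they hold. By Fact~\ref{fact:hoeffding}, with probability at least $1-e^{-\theta^2m/2}\ge0.9$, the sum of $y$ and the columns of $T$ has weight at most $(\frac12-\frac\theta2)m$. Condition on $y$ and those columns. All other vectors in the lists are still independent and uniform, so we have a planted instance. The solver then records $T$ with probability at least $0.9$.

Hence, after a number of rounds depending only on $k$, every $T$ with $\mu_T\ne0$ has been recorded with probability at least $0.99$. Estimate $\mu_T$ within $\theta/3$ for each recorded set, and keep the sets whose estimate exceeds $\theta/2$ in absolute value. Their union is the set of relevant variables. Finally, determine each of the at most $2^k$ values of $F$ by a majority vote. These last two steps succeed with probability $0.99$ using a number of fresh examples that depends only on $k$ and $\gamma$.
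\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ksum}]
Let $\gamma=2^{-k-2}$ and $m=\lceil\max\{D(k,\gamma),2\gamma^{-2}\}\log n\rceil$. Choose $D'$ so that $Q\ge n^{D'(k)}$ implies $Q\ge2^{m+1}$. Map each residue $a$ in the input, including the target, to a random vector $\zeta(a)\in\{\pm1\}^m$. All coordinates are drawn independently, with
\[
\E[\zeta_j(a)]=\cos(2\pi2^ja/Q)\qquad(0\le j<m).
\]
Identify $\{\pm1\}$ with $\F_2$. We show that the result is a planted instance with high probability.

Let $a$ be uniform and let $J$ be a nonempty set of coordinates. Write each cosine as the average of two exponentials. Then $\E\prod_{j\in J}\zeta_j(a)$ is the fraction of sign vectors $s\in\{\pm1\}^J$ with $\sum_js_j2^j\equiv0\pmod Q$. This sum is a nonzero integer of absolute value less than $Q$, so the fraction is $0$. Hence the non-solution residues give uniform vectors, independent of each other and of the rest.

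Let $a_1,\dots,a_k$ be the summands and $t$ their sum, and put $\epsilon_j=\zeta_j(t)\prod_i\zeta_j(a_i)$. By the same expansion, $\E\prod_{j\in J}\epsilon_j$ is the fraction of sign arrays $(s_{i,j})_{0\le i\le k,\,j\in J}$ such that
\[
\sum_{j\in J}(s_{0,j}+s_{i,j})2^j\equiv0\pmod Q\qquad\text{for all }i\in[k].
\]
These sums have absolute value less than $2^{m+1}\le Q$, and their coefficients lie in $\{0,\pm2\}$. So they vanish exactly when $s_{i,j}=-s_{0,j}$ for all $i,j$, and the fraction is $2^{-k|J|}$. Thus the $\epsilon_j$ are independent, and each equals $-1$ with probability $\frac12-2\gamma$.

By Fact~\ref{fact:hoeffding}, the error has weight at most $(\frac12-\gamma)m$, except with probability $e^{-4}<0.02$. Computing the cosines to $O(\log(knm))$ bits changes the distribution by at most $0.01$. So the solver finds the summands with probability at least $0.8$.
\end{proof}

\section{From \textsc{VectorSum} to Tree Instances}\label{sec:hybrid}

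This section proves Lemma~\ref{lem:hybrid}. Since $m=|\Tc|\ell d$, we can view a vector $v\in\F_2^m$ as a family of disjoint blocks $v_\tau\in\F_2^{\ell\times d}$, one for each $\tau\in\Tc$.

\subsection{Threads and Hybrids}

For a node $\nu$ let $N_\nu=2^{|\nu|}n$, so that $N_a=N$ for every leaf $a$. For each internal node $\nu$ and each $i\in\{0,\dots,k\}$, draw an independent uniformly random injection
\[
\sigma_{\nu i}\colon[N_\nu]\to[N_{\nu i}].
\]
If $\mu$ is a prefix of $\mu'$, let $\sigma_{\mu\to\mu'}\colon[N_\mu]\to[N_{\mu'}]$ be the composition of the injections along the path from $\mu$ to $\mu'$. It is the identity if $\mu=\mu'$.

A \emph{thread} is a pair $(\nu,t)$, where $\nu$ is internal and $t\in[N_\nu]$. To \emph{activate} it, draw a fresh uniform $e^{\nu,t}\in\F_2^m$ of weight $w$, and for every $\tau\in\Tc_\nu$ overwrite one table entry:
\begin{equation}\label{eq:activate}
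u_{\tau,0}\bigl(\sigma_{\nu\to\tau_0}(t)\bigr)\;:=\;e^{\nu,t}_\tau+\sum_{i=1}^ku_{\tau,i}\bigl(\sigma_{\nu\to\tau_i}(t)\bigr).
\end{equation}
Threads at different nodes involve different tables. Threads at the same node involve different addresses, by injectivity. So distinct threads read and write disjoint sets of entries.

Let $R$ be the number of threads. There are at most $b^b$ internal nodes, so $R\le b^bN$. List the internal nodes in order of decreasing depth. List the threads node by node in that order, and by increasing $t$ within a node.

\begin{definition}[The Hybrid $H_r$]
Draw the injections. Draw all table entries independently and uniformly. Activate the first $r$ threads, and output the tables.
\end{definition}

\subsection{The Two Endpoints}

\begin{proof}[Proof of \textbf{(R1)}]
In $H_0$ all entries are uniform. Fix $\tau$ and the addresses of its $b$ leaves. The lanes of $s_\tau(z)$ are independent and uniform, so each is light with probability at most $p$ by Fact~\ref{fact:hoeffding}. At least $\ell/2$ of them are light with probability at most $2^\ell p^{\ell/2}$. By a union bound, $N\le2^\ell$, and \eqref{eq:p}, the sample fails to be a no-instance with probability at most
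\[
|\Tc|\,N^b\,2^\ell p^{\ell/2}\le|\Tc|\left(2^{b+1}\sqrt p\right)^\ell\le\frac1{200}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \textbf{(R2)}]
Follow the first thread of the root downwards. That is, put $t_\nu=\sigma_{\mathrm{root}\to\nu}(1)$ for every node $\nu$, and $z_a=t_a$ for every leaf $a$. For $\tau\in\Tc_\nu$ we have $z_{\tau_i}=\sigma_{\nu\to\tau_i}(t_\nu)$. In $H_R$ the thread $(\nu,t_\nu)$ is active, so \eqref{eq:activate} gives
\[
s_\tau(z)=e_\tau^{\nu,t_\nu}.
\]
The noise vectors are independent of the injections. Hence each lane of $s_\tau(z)$ consists of $d$ bits sampled without replacement from a population of mean $w/m\le\frac12-\gamma$. By Fact~\ref{fact:hoeffding}, it fails to be light with probability at most $p$.

Let $\Lambda$ be the set of $j$ such that lane $j$ of $s_\tau(z)$ is light for every $\tau$. Each $j$ is missing from $\Lambda$ with probability at most $|\Tc|p$. By Markov's inequality and \eqref{eq:p}, $\Pr[|\Lambda|<\ell/2]\le2|\Tc|p\le0.01$.
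\end{proof}

\subsection{Embedding an Instance in One Thread}

Let $(\nu,t)$ be the $r$-th thread. The algorithm $\Sim(r,A,y)$ does the following.
\begin{enumerate}[label=\textbf{(S\arabic*)}]
\item Sample tables from $H_{r-1}$, and remember the injections.
\item For $i\in\{0,\dots,k\}$, let $B_i=[N_{\nu i}]\setminus\sigma_{\nu i}([t-1])$. Note that $|B_i|>2N_\nu-N_\nu\ge n$. Independently draw a uniform element $\phi_0\in B_0$ and uniform injections $\phi_i\colon[n]\to B_i$ for $i\in[k]$.
\item For all $\tau\in\Tc_\nu$, $i\in[k]$, and $x\in[n]$, overwrite $u_{\tau,i}\bigl(\sigma_{\nu i\to\tau_i}(\phi_i(x))\bigr):=A_i(x)_\tau$.
\item For all $\tau\in\Tc_\nu$, overwrite $u_{\tau,0}\bigl(\sigma_{\nu0\to\tau_0}(\phi_0)\bigr):=y_\tau$. Output the tables.
\end{enumerate}
This takes FPT time.

\begin{proof}[Proof of \textbf{(R3)}]
Let $\mathcal F$ consist of all values of all injections, except the values $\sigma_{\nu i}(t')$ with $0\le i\le k$ and $t'\ge t$. We make two observations.

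First, the injection $\sigma_{\nu i}$ is used only by threads at $\nu$ and at proper ancestors of $\nu$. The threads at proper ancestors come after $(\nu,t)$ in our order. So the first $r-1$ threads use only values in $\mathcal F$. The $r$-th thread also uses $\sigma_{\nu0}(t),\dots,\sigma_{\nu k}(t)$. Given $\mathcal F$, these are independent and uniform in $B_0,\dots,B_k$.

Second, condition on $\mathcal F$ and $\phi_0,\dots,\phi_k$. The entries overwritten in \textbf{(S3)} and \textbf{(S4)} are distinct. They lie in tables of transversals at $\nu$, where the only active threads are $(\nu,t')$ with $t'<t$. Those threads do not read or write these entries, because $\phi_i$ avoids $\sigma_{\nu i}([t-1])$ and $\sigma_{\nu i\to\tau_i}$ is injective. So after \textbf{(S1)}, these entries are uniform and independent of each other and of all other entries.

Suppose $(A,y)\sim\Uc$. The blocks $A_i(x)_\tau$ and $y_\tau$ are independent and uniform, so \textbf{(S3)} and \textbf{(S4)} merely resample those entries. The output has law $H_{r-1}$.

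Suppose $(A,y)\sim\Pc_w$, with hidden $x^*$ and $e$. Condition also on $x^*$ and $e$. The lists $A$ are still uniform, so \textbf{(S3)} again only resamples. After \textbf{(S3)}, the tables therefore have the law of $H_{r-1}$ given $\mathcal F$, whatever the values of $\phi_0,\dots,\phi_k,x^*,e$. Step \textbf{(S4)} writes
\[
y_\tau=e_\tau+\sum_{i=1}^kA_i(x^*_i)_\tau=e_\tau+\sum_{i=1}^ku_{\tau,i}\bigl(\sigma_{\nu i\to\tau_i}(\phi_i(x_i^*))\bigr).
\]
This is exactly the activation \eqref{eq:activate} of $(\nu,t)$ with noise $e$, with $\phi_0$ in place of $\sigma_{\nu0}(t)$, and with $\phi_i(x_i^*)$ in place of $\sigma_{\nu i}(t)$. Given $\mathcal F$, the elements $\phi_0,\phi_1(x_1^*),\dots,\phi_k(x_k^*)$ are independent and uniform in $B_0,\dots,B_k$, and $e$ is an independent uniform vector of weight $w$. By the first observation, the output has law $H_r$.
\end{proof}

\section{PCP for Tree Instances}\label{sec:pcp}

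This section proves Lemma~\ref{lem:pcp}. Within one lane, the contents of all tables at the chosen addresses form a string whose length depends only on $k$ and $\gamma$. We encode that string by the long code, in all lanes at once.

\subsection{The Verifier}

Let $I=\Tc\times\{0,\dots,k\}\times[d]$. A string $\omega\in\F_2^I$ has blocks $\omega_{\tau,i}\in\F_2^d$. Define
\[
\Phi=\Bigl\{\omega\in\F_2^I:\ \textstyle\sum_{i=0}^k\omega_{\tau,i}\text{ is light for every }\tau\in\Tc\Bigr\}.
\]
Note that $0\in\Phi$. Let $\Gc$ be the ring of all functions $\Phi\to\F_2$.

For a leaf $a$, let $I_a$ be the set of $(\tau,i,s)\in I$ with $\tau_i=a$. For an address $x\in[N]$ and a lane $j$, let $U_a(x,j)\in\F_2^{I_a}$ be the string whose block $(\tau,i)$ is lane $j$ of $u_{\tau,i}(x)$. For $\rho\in\F_2^I$, let $\rho_a$ be its restriction to $I_a$, and define $g_{a,\rho}\in\Gc$ by $g_{a,\rho}(\omega)=\langle\rho_a,\omega|_{I_a}\rangle$.

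The proof has three kinds of symbols, each with at most $2^\ell\le2N$ possible values:
\begin{itemize}
\item an address $z_a\in[N]$ for every leaf $a$;
\item one set $\Lambda\subseteq[\ell]$ with $|\Lambda|\ge\ell/2$;
\item a vector $Z_g\in\F_2^\ell$ for every $g\in\Gc$.
\end{itemize}
The verifier draws uniform $g,g',h\in\Gc$, $a\in\Lc$, and $\rho\in\F_2^I$. It then runs one of three tests, chosen uniformly. Here $\odot$ is the coordinatewise product.
\begin{enumerate}[label=\textbf{(T\arabic*)}]
\item Check that $Z_g+Z_h=Z_{g+h}$.
\item Check that $Z_g\odot Z_{g'}=Z_{gg'+h}+Z_h$ and that $Z_{1+h}+Z_h$ is the all-ones vector.
\item Check that $(Z_{g_{a,\rho}+h}+Z_h)[j]=\langle\rho_a,U_a(z_a,j)\rangle$ for every $j\in\Lambda$.
\end{enumerate}
Each test reads at most five symbols.

\subsection{Completeness and Soundness}

\begin{claim}[Completeness]\label{clm:complete}
For a yes-instance, some proof is always accepted.
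\end{claim}
\begin{proof}
Take $z$ and $\Lambda$ from Definition~\ref{def:tree}. For $j\in\Lambda$, let $\omega^j$ be the string whose block $(\tau,i)$ is lane $j$ of $u_{\tau,i}(z_{\tau_i})$. It lies in $\Phi$. For $j\notin\Lambda$, let $\omega^j=0$. Setting $Z_g[j]=g(\omega^j)$ passes all three tests.
\end{proof}

\begin{claim}[Soundness]\label{clm:sound}
For a no-instance, every proof is rejected with probability greater than $1/150$.
\end{claim}
\begin{proof}
Suppose not. Then each test rejects with probability at most $\delta=1/50$. By \textbf{(T1)} and Fact~\ref{fact:blr}, there is an additive map $\tilde Z\colon\Gc\to\F_2^\ell$ that differs from $Z$ on at most a $2\delta$ fraction of $\Gc$.

Each of the five positions read by \textbf{(T2)} is uniform in $\Gc$. So with probability at least $1-11\delta>3/4$ over $g,g'$, we have $\tilde Z_g\odot\tilde Z_{g'}=\tilde Z_{gg'}$ and $\tilde Z_1$ is all ones. Fix a lane $j$ and let $\chi(g)=\tilde Z_g[j]$. Then $\chi(1)=1$. The map $(g,g')\mapsto\chi(g)\chi(g')+\chi(gg')$ is bilinear over $\F_2$. A nonzero bilinear form is nonzero with probability at least $1/4$, so this one vanishes identically.

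The indicator functions $1_\omega$ of the points of $\Phi$ sum to $1$. Hence $\chi(1_{\omega^j})=1$ for some $\omega^j\in\Phi$. For every $g\in\Gc$ we get
\[
\tilde Z_g[j]=\chi(g)\,\chi(1_{\omega^j})=\chi(g\cdot1_{\omega^j})=g(\omega^j).
\]

Call a leaf $a$ \emph{honest} if $\omega^j|_{I_a}=U_a(z_a,j)$ for all $j\in\Lambda$. Suppose $a$ is not honest, and fix a lane $j\in\Lambda$ that shows it. With probability $1/2$ over $\rho$, we have $\tilde Z_{g_{a,\rho}}[j]\ne\langle\rho_a,U_a(z_a,j)\rangle$. The two positions of $Z$ read by \textbf{(T3)} are uniform, so given $a$ the test rejects with probability at least $\frac12-4\delta$. The fraction of dishonest leaves is therefore at most $\delta/(\frac12-4\delta)<\frac12$.

By Fact~\ref{fact:tree}, some transversal $\tau$ consists of honest leaves. For each $j\in\Lambda$, lane $j$ of $s_\tau(z)$ equals $\sum_i\omega^j_{\tau,i}$, which is light because $\omega^j\in\Phi$. Since $|\Lambda|\ge\ell/2$, this contradicts the definition of a no-instance.
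\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pcp}]
Repeat queries so that every test makes exactly five. The CSP has one variable for each proof symbol. It also has one variable for each outcome of the verifier's random choices, ranging over $5$-tuples of answers. Each outcome variable takes part in five constraints. The $s$-th says that the tuple is accepting and that its $s$-th entry equals the $s$-th queried symbol.

A proof that is always accepted gives a satisfying assignment. Every outcome on which a proof is rejected violates at least one of its five constraints. So Claims~\ref{clm:complete} and~\ref{clm:sound} give the stated values. The number of variables depends only on $k$ and $\gamma$, the alphabet has size at most $(2N)^5$, and the constraints can be listed in FPT time.
\end{proof}

\section{From Distinguishing to Search}\label{sec:search}

This section proves Lemma~\ref{lem:search}. We first find the solution with inverse polynomial probability, and then amplify.

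\subsection{A Weak Solver}

\begin{claim}\label{clm:weak}
Under the hypothesis of Lemma~\ref{lem:search}, there is a randomized FPT-time algorithm $\Wc$ with the following property. For $m=m(k,\gamma,n)$ and $w\le(\frac12-\gamma)m$, given $w$ and $(A,y)\sim\Pc_w$, it outputs a list of tuples that contains $x^*$ with probability at least $\alpha/(2m)$.
\end{claim}
\begin{proof}
Let $\Pc^j$ be $\Pc_w$ with the coordinates $j+1,\dots,m$ of $y$ replaced by fresh uniform bits. Then $\Pc^0=\Uc$ and $\Pc^m=\Pc_w$. So for some $j\in[m]$, $\Dc$ accepts $\Pc^j$ with probability at least $\alpha/m$ higher than $\Pc^{j-1}$.

Let $\rho\in\F_2^{kn}$ collect the $j$-th coordinates of all list vectors, and let $s\in\F_2^{kn}$ be the indicator vector of $x^*$. Under $\Pc^j$ we have $y_j=\langle\rho,s\rangle+e_j$, and under $\Pc^{j-1}$ the bit $y_j$ is uniform. Let $\xi$ consist of $x^*$, $e$, all other coordinates of $A$, the fresh bits in positions $j+1,\dots,m$, and the coins of $\Dc$. It is independent of $\rho$, and it determines $y_1,\dots,y_{j-1}$.

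For fixed $\xi$ and $c\in\{0,1\}$, let $F_c(\rho)=-1$ if $\Dc$ accepts when the $j$-th coordinates are $\rho$ and $y_j=c$. Let $F_c(\rho)=1$ otherwise. The difference between the two acceptance probabilities equals
\[
\E_\xi\Bigl[\tfrac14(-1)^{e_j}\bigl(\hat F_1(s)-\hat F_0(s)\bigr)\Bigr]\le\tfrac12\,\E_\xi\Bigl[\max_c|\hat F_c(s)|\Bigr].
\]
The maximum is at most $1$ and has mean at least $2\alpha/m$. Hence it is at least $\alpha/m$ with probability at least $\alpha/m$.

Given $(A,y)$, the algorithm can choose the fresh bits and the coins itself, and then evaluate $F_0$ and $F_1$ at any point. It applies Fact~\ref{fact:gl} with threshold $\alpha/m$ to both functions, for every $j\in[m]$. It outputs all tuples whose indicator vectors appear.
\end{proof}

\subsection{Amplification}

We are given a planted instance with parameters $(k,2\gamma,n,m_0)$. Put $n'=n^2$ and $m=m(k,\gamma,n')$. By \eqref{eq:params}, $m\le(b+3)|\Tc|d\log n$. We define $D(k,2\gamma)=(b+3)|\Tc|d$, so that $m_0\ge m$. By \eqref{eq:params} and \eqref{eq:p},
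\begin{equation}\label{eq:unique}
n^ke^{-2\gamma^2m}\le0.01.
\end{equation}

Keep a uniformly random set of $m$ coordinates and discard the rest. By Fact~\ref{fact:hoeffding} and \eqref{eq:unique}, except with probability $0.01$, the remaining error $e=y+\sum_iv_i$ has weight $w\le(\frac12-\gamma)m$. Fix such a choice of coordinates. Now $x^*$, the $v_i$, $y$, and $e$ are fixed, and the collection $J$ of non-solution vectors is uniform.

Call $x\in[n]^k$ \emph{valid} if $|y+\sum_iA_i(x_i)|\le(\frac12-\gamma)m$. For $x\ne x^*$ this sum is uniform. So by \eqref{eq:unique}, $x^*$ is the only valid tuple except with probability $0.01$. It remains to produce a short list that contains $x^*$.

A \emph{trial} does the following.
\begin{enumerate}
\item Apply a uniform permutation $\pi$ of the $m$ coordinates to all vectors, including $y$.
\item Draw uniform $r_1,\dots,r_k\in\F_2^m$. Add $r_i$ to every vector of list $i$, and add $\sum_ir_i$ to the target.
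\item Draw uniform injections $\psi_i\colon[n]\to[n']$. Move the vectors of list $i$ to the positions given by $\psi_i$, and fill the other positions with fresh uniform vectors.
\item Run $\Wc$ on the new instance, which has lists of length $n'$.
\end{enumerate}
The new instance has solution $x'=(\psi_i(x_i^*))_i$, solution vectors $v_i'=\pi v_i+r_i$, and error $e'=\pi e$. Let $J'$ be the sequence of its $k(n'-1)$ non-solution vectors. Then $J'$ is uniform and independent of $(\pi,r,\psi)$. So the new instance has law $\Pc_w$ when $J$ is random.

Let $E$ be the event that $\Wc$ lists $x'$. By Claim~\ref{clm:weak} for length $n'$,
\[
\Pr[E]\ge\beta:=\frac1{4m(2b)^bn'}.
\]
Since $\log(1/\beta)=O_{k,\gamma}(\log n)$, there is a computable $n_0(k,\gamma)$ such that $\log(1/\beta)/n\le10^{-4}$ for all $n\ge n_0$. For $n<n_0$ we try all $n^k$ tuples, so assume $n\ge n_0$.

\begin{claim}\label{clm:amplify}
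With probability at least $0.98$ over $J$, we have $\Pr[E\mid J]\ge\beta/2$.
\end{claim}
\begin{proof}
Let $\kappa=(x',v',e')$. Conditioning on $E$ changes the law of $(\kappa,J')$ by relative entropy at most $\log(1/\beta)$. Before conditioning, $J'$ is uniform given $\kappa$. So the chain rule gives
\[
\E_{\kappa\mid E}\bigl[\Delta(J'\mid\kappa,E)\bigr]\le\log(1/\beta),
\]
where $\Delta(J'\mid\kappa,E)$ is $\Delta$ of the conditional law of $J'$.

The event $E$ is determined by $\kappa$, $J'$, and the coins of $\Wc$. Hence, given $\kappa$ and $E$, the triple $(\pi,r,\psi)$ is independent of $J'$ and has the same law as given $\kappa$ alone. In particular, let $S$ be the set of positions of $J'$ that hold vectors coming from $J$. It contains each position with probability exactly $\frac{n-1}{n'-1}\le\frac1n$.

For fixed $(\pi,r,\psi)$, the collection $J$ is a bijective image of $J'_S$. By convexity and Fact~\ref{fact:shearer},
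\[
\Delta(J\mid E)\le\frac1n\,\E_{\kappa\mid E}\bigl[\Delta(J'\mid\kappa,E)\bigr]\le10^{-4}.
\]
So the law of $J$ given $E$ is within statistical distance $0.01$ of uniform.

Let $\mathcal B$ be the set of $J$ with $\Pr[E\mid J]<\Pr[E]/2$. By Bayes' rule, $\Pr[J\in\mathcal B\mid E]\le\Pr[J\in\mathcal B]/2$. Therefore $\Pr[J\in\mathcal B]/2\le0.01$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
For each possible weight $w\le(\frac12-\gamma)m$, run $\lceil10/\beta\rceil$ independent trials. Pull each listed tuple back through $\psi$ when possible, and output the first valid tuple found.

If $J$ satisfies Claim~\ref{clm:amplify}, then the trials with the correct $w$ all miss $x^*$ with probability at most $e^{-5}<0.01$. The other ways to fail are a bad choice of coordinates, a second valid tuple, and an exceptional $J$. The total failure probability is at most $0.01+0.01+0.01+0.02<0.1$.

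Both $1/\alpha$ and $1/\beta$ are at most a computable function of $k,\gamma$ times a fixed polynomial in $n$. So the running time is $f(k,\gamma)\cdot(nm_0)^c$ for a computable $f$ and a constant $c$.
\end{proof}

\end{document}
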